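\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Lfr}{\mathfrak{L}}
\newcommand{\Rfr}{\mathfrak{R}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\vev}[1]{\langle #1\rangle}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\allowdisplaybreaks

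\begin{document}

\title[Quantum KdV Hamiltonians and WKB periods]{Ground-state eigenvalues of \protect\\ quantum KdV Hamiltonians and WKB periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ground-state case of the ODE/IM conjecture for the local integrals of motion of the quantum $\mathfrak{sl}_r$ KdV system. For every $r$ and every spin, the eigenvalue on a highest weight vector is a WKB period of an explicit differential equation of order $r$. For this purpose, we split each screening current into two halves at distance $h$, and show that the logarithm of the resulting deformed integrals expands in local operators. A linear combination of its coefficients, divided by $h^n$, converges to the integral of spin $n$, and its eigenvalue converges to the period.
\end{abstract}

\maketitle

\section{Introduction}

This paper computes the highest weight eigenvalues of all local integrals of motion of the $W$-algebras of type $A$, by obtaining these integrals as limits of explicit deformed ones.

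\subsection{History}
Feigin and Frenkel \cite{FF96} proved that the Hamiltonians of the $\mathfrak{sl}_r$ KdV hierarchy can be quantized. For each $n>0$ not divisible by $r$ there is a local integral of motion $I_n$ of spin $n$, characterized by commuting with the $r$ screening operators of the affine root system. Their argument is cohomological, and it gives no formula for $I_n$ or for its eigenvalues.

For $r=2$, Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ96,BLZ97} constructed nonlocal $T$- and $Q$-operators, and conjectured that the $I_n$ are the coefficients of their asymptotic expansions. Dorey and Tateo \cite{DT99} and the authors of \cite{BLZ01} identified the ground-state eigenvalue of the $Q$-operator with the spectral determinant of an anharmonic oscillator. The equation for general $r$ was found in \cite{DDT00}; see also \cite{BHK02}. In a logarithmic coordinate it reads
\begin{equation}\label{eq:ODE}
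(\partial+a_1)(\partial+a_2)\cdots(\partial+a_r)\,\psi=\Lambda^r\,(e^{x}-e^{\beta x})\,\psi .
\end{equation}
Here $a=(a_1,\dots,a_r)$ is the highest weight, and $\beta$ fixes the central charge $c=(r-1)\big(1-r(r+1)(\beta-1)^2/\beta\big)$. These works lead to the conjecture that the eigenvalue of $I_n$ on the highest weight vector is the $n$-th WKB period of \eqref{eq:ODE}. It is the basic case of the ODE/IM correspondence, which was extended conjecturally to excited states in \cite{BLZ03} and to affine opers in \cite{FF11,LVY19}.

The two sides of the correspondence are known to satisfy the same functional relations \cite{MRV16,FH18}. These relations concern the nonlocal operators, and the passage to the $I_n$ rests on the conjectural asymptotics. To our knowledge, for general $\beta$ the statement about $I_n$ has been verified only for finitely many spins, by computing both sides; see \cite{IZ25,KP25} for recent computations. Our aim is to prove it for all $n$ and $r$. We do not treat excited states or other Lie types, and we neither use nor prove the asymptotic expansion of the $Q$-operator.

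Our strategy is taken from the work of Choi and Suh \cite{CS26}, who develop a suggestion of \cite{FR96}. They put $q=e^{-h}$ in the free field realization of a deformed $W$-algebra. Each deformed generator on its own degenerates to the lowest classical field. The higher fields appear after one forms a linear combination of the generators and divides by a high power of $h$. We apply this procedure to integrals of motion in place of generators.

\subsection{Deformed integrals of motion}
The identity to be proved is polynomial in $\beta$, so we may assume that $\beta$ is a large even integer. The screening currents then belong to a lattice vertex algebra. We replace them by the split currents
\[
V_l(x)=e^{\epsilon_l}(x+h/2)\,e^{-\epsilon_{l+1}}(x-h/2),\qquad l\in\ZZ/r\ZZ ,
\]
and integrate $k$ copies of $h^{\beta-1}\sum_lV_l$ over one circle. This gives operators $\Q_k$, and we define $\R_k$ by $\sum_k\lambda^k\R_k=\log\sum_k\lambda^k\Q_k/k!$.

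The $\Q_k$ are close relatives of the nonlocal integrals with shifted screening currents of \cite{FKSW07,FJM17}. We compute their ground-state expectation values by the Jack polynomial method of Fendley, Lesage and Saleur \cite{FLS95}. The link with local operators is our first theorem.

\begin{thm}[Theorem~\ref{thm:local}]
Each $\R_k$ has an expansion $\sum_{w\ge0}h^{w-1}o(R_{k,w})$, where $o(R_{k,w})$ is the integral of a local field of conformal weight $w$.
\end{thm}

\subsection{Local integrals from deformed integrals}
The operator $h\R_{rj}$ tends to a scalar as $h\to0$, so the $I_n$ are hidden in the higher terms. We show that the normalized eigenvalue of the term of weight $w$ is a rational function of $\nu=j(\beta-1)$. A pole at $\nu=n/r$ first occurs for $w=n+1$. Its residue is a multiple of the normalized WKB period $\Phi_n(a)$ of Definition~\ref{def:Phi}. By Lagrange interpolation, taking this residue amounts to forming a finite linear combination $\Rfr_n$ of the operators $h^{-n}\R_{rj}$. Finally, we prove that the cancellation of lower terms on highest weight vectors forces their cancellation as operators.

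\begin{thm}[Theorem~\ref{thm:main}]
Let $r\ge2$, and let $n\ge1$ be not divisible by $r$. The eigenvalue of $I_n$ on the highest weight vector of weight $a$ is $c_n(\beta)\Phi_n(a)$, where the nonzero polynomial $c_n(\beta)$ depends only on the normalization of $I_n$. For all sufficiently large even $\beta$, the operator $c_n(\beta)\Rfr_n$ converges to $I_n$ as $h\to0$.
\end{thm}

\noindent The argument is displayed in the following square.
\begin{equation*}
\begin{tikzcd}[column sep=huge,row sep=large]
\Rfr_n \arrow[r,"h\to0"] \arrow[d,"\text{ground state}"'] & I_n \arrow[d,"\text{ground state}"]\\
\text{traces of a difference operator} \arrow[r,"h\to0"] & \text{WKB period}
\end{tikzcd}
\end{equation*}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} defines the two sides of the correspondence. In Section~\ref{sec:deformed}, we construct the deformed integrals, prove their locality and describe their possible leading terms. Section~\ref{sec:eigen} computes their ground-state expectation values, and Section~\ref{sec:main} contains the proof of the main theorem. Two commutation relations used in Section~\ref{sec:deformed} are verified in Appendix~\ref{app}.

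\section{Local integrals of motion and WKB periods}\label{sec:prelim}
In this section, we fix our conventions for the integrals $I_n$ and the periods $\Phi_n$. Throughout, $r\ge2$, the index $l$ runs over $\ZZ/r\ZZ$, and $\epsilon_1,\dots,\epsilon_r$ is the standard basis of $\ZZ^r$.

\subsection{Local integrals of motion}
Let $\pi=\CC[\partial^kJ_l\mid k\ge0]$ be the Heisenberg vertex algebra with $J_l(u)J_m(0)\sim\beta\delta_{lm}/u^2$. The element $\partial^kJ_l$ has weight $k+1$. For $\gamma\in\ZZ^r$, let $\pi_\gamma=\pi e^\gamma$ be the Fock module with
\[
J_l(u)e^\gamma\sim\beta\gamma_l\,e^\gamma/u,\qquad \partial e^\gamma=(\gamma\cdot J)e^\gamma .
\]
Put $\alpha_l=\epsilon_l-\epsilon_{l+1}$. The \emph{screening operators} $S_l=\Res_uY(e^{\alpha_l},u):\pi\to\pi_{\alpha_l}$ commute with $\partial$, and their matrices in the monomial bases are polynomial in $\beta$. We have $\pi=\pi'\otimes\pi''$, where $\pi'$ is generated by the $J_l-J_{l+1}$ and $\pi''$ by $\bar J=\sum_lJ_l$. The $S_l$ act on the first factor only.

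\begin{defn}
For $n\ge0$, the space $\Ical_n$ of \emph{local integrals of motion of spin $n$} consists of the classes $A\in\pi'/\partial\pi'$ of weight $n+1$ such that $S_lA\in\partial\pi_{\alpha_l}$ for all $l$. We put $\Ical_{-1}=0$.
\end{defn}

\begin{thm}[\cite{FF96}]\label{thm:FF}
Fix $n\ge0$. The following hold for all but finitely many $\beta$.
\begin{enumerate}
\item The dimension of $\Ical_n$ is $0$ if $r$ divides $n$, and $1$ otherwise.
\item No nonzero element of $\pi'$ of weight $n+1$ is annihilated by all the $S_l$.
\end{enumerate}
\end{thm}

For $r\nmid n$, we fix $I_n\in\pi'[\beta]$ representing a generator of $\Ical_n$ over $\CC(\beta)$. It spans $\Ical_n$ for all but finitely many values of $\beta$.

For $a\in\CC^r$, let $\Fcal_a$ be the Fock space with highest weight vector $|a\rangle$, on which
\[
J_l(x)=\sum_{k\in\ZZ}J_{l,k}e^{-kx},\qquad [J_{l,k},J_{m,k'}]=\beta k\,\delta_{lm}\delta_{k+k',0},\qquad J_{l,0}=a_l .
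\]
As in \cite{BLZ96,Z96}, every $A\in\pi$ gives a field $A(x)$ on the cylinder $\CC/2\pi i\ZZ$. These fields are determined by the rules that $(\partial A)(x)=\partial_xA(x)$ and that the Laurent expansion of $A(x+u)B(x)$ at $u=0$ is $(Y(A,u)B)(x)$. We write $\oint$ for the mean value over a circle $\operatorname{Re}x=\mathrm{const}$, and set $o(A)=\oint A(x)$. Then
\[
o(\partial A)=0,\qquad [o(A),B(x)]=(A_{(0)}B)(x).
\]
For an operator $X$, let $\vev X$ be the coefficient of $|a\rangle$ in $X|a\rangle$. For $A\in\pi$ we abbreviate $\vev A=\vev{o(A)}$. This is the \emph{ground-state eigenvalue} of $A$, and it is a polynomial in $a$ and $\beta$. If $A$ has weight $w$, then $\vev A$ has degree at most $w$ in $a$, and its part of degree $w$ is obtained by replacing $J_l$ with $a_l$ and all derivatives with $0$. For instance, $\vev{J_l^2}=a_l^2-\beta/12$.

\subsection{WKB periods}
For $\beta\ne1$, put
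\[
P(s)=\prod_l(s+a_l),\qquad W=e^x-e^{\beta x},\qquad v=W'/W,\qquad \Lcal=P(\partial)\circ W^{-1}.
\]
Then $v'=-(v-1)(v-\beta)$. For $\nu\notin\ZZ_{\le0}$, there is a unique linear functional $\mathsf m_\nu$ on $\CC[v]$ with $\mathsf m_\nu(1)=1$ which vanishes on the image of $\partial-\nu v$. It is given by
\begin{equation}\label{eq:moments}
(\nu+k)\,\mathsf m_\nu(v^{k+1})=k(1+\beta)\,\mathsf m_\nu(v^k)-k\beta\,\mathsf m_\nu(v^{k-1}),\qquad k\ge0.
\end{equation}
Let $\Gamma$ be a closed contour along which $W^{-\nu}$ is single-valued, for example a Pochhammer contour. By uniqueness,
\begin{equation}\label{eq:period}
\int_\Gamma W^{-\nu}f(v)\,dx=\mathsf m_\nu(f)\int_\Gamma W^{-\nu}dx .
\end{equation}

\begin{defn}\label{def:Phi}
For $n\ge1$, the \emph{normalized WKB period} is
\[
\Phi_n(a)=\mathsf m_{n/r}\big(W^{n/r}\res\Lcal^{n/r}\big),
\]
where $\res$ denotes the coefficient of $\partial^{-1}$ in a pseudodifferential operator.
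\end{defn}

To explain the name, write the formal solution of \eqref{eq:ODE} as $\psi'/\psi=\Lambda W^{1/r}+\sum_{n\ge0}\chi_n\Lambda^{-n}$. It is classical that $n\chi_n+\res\Lcal^{n/r}$ is a total derivative \cite{W81}. Hence
\[
\int_\Gamma\chi_n\,dx=-\frac{\Phi_n(a)}{n}\int_\Gamma W^{-n/r}dx .
\]

We will need a deformation of $\Lcal$ by a shift operator. For an integer $\nu\ge0$, define the coefficients $c_{e,m}(\nu)$ by
\begin{equation}\label{eq:symbol}
(e^{-t\partial}\Lcal)^\nu e^{sx}=s^{r\nu}e^{-\nu ts}\,W^{-\nu}\sigma_\nu\,e^{sx},\qquad \sigma_\nu=\sum_{e,m\ge0}c_{e,m}(\nu)\,t^es^{-m}.
\end{equation}

\begin{lem}\label{lem:symbol}
\mbox{}
\begin{enumerate}
\item The coefficient $c_{e,m}$ is a polynomial in $\nu,v,a,\beta$. Its degree is at most $2(e+m)$ in $\nu$ and at most $e+m$ in $v$.
\item We have $\Phi_n=\mathsf m_{n/r}\big(c_{0,n+1}(n/r)\big)\in\CC[a,\beta]$.
\item The polynomial $\Phi_n$ depends only on the differences $a_l-a_m$. If $r\nmid n$, its part of top degree in $a$ has degree $n+1$ and is independent of $\beta$.
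\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\sigma_0=1$ and
\[
\sigma_{\nu+1}=e^{-t\nabla}\prod_l\Big(1+\frac{\nabla+a_l}{s}\Big)\sigma_\nu,\qquad\nabla=\partial-(\nu+1)v .
\]
The operator $\nabla$ raises each of the degrees in $\nu$ and $v$ by at most one. By induction on $w=e+m$, the difference $c_{e,m}(\nu+1)-c_{e,m}(\nu)$ is a polynomial of degree at most $2w-1$ in $\nu$ and at most $w$ in $v$. Summing over $\nu$ gives (1).

(2) The coefficients of $W^{1/r}\Lcal^{1/r}$ lie in $\CC[v,a,\beta]$. The same induction shows that the coefficient of $\partial^{k-m}$ in $(\Lcal^{1/r})^k$ is $W^{-k/r}$ times a polynomial in $k,v,a,\beta$. This polynomial equals $c_{0,m}(k/r)$ when $r$ divides $k$, and therefore for all $k$.

(3) Adding a constant to all the $a_l$ conjugates $\Lcal$ by an exponential. This translates $\partial$ and does not change $\res\Lcal^{n/r}$. By the recursion, $\Phi_n$ has degree at most $n+1$ in $a$, and its part of degree $n+1$ is the coefficient of $s^{-1}$ in $P(s)^{n/r}$. At $a=(1,0,\dots,0)$ this coefficient is $\binom{n/r}{n+1}\ne0$.
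\end{proof}

\section{Deformed integrals of motion}\label{sec:deformed}
In this section, we define the operators $\R_k$ and study their expansions at $h=0$. Here and in Section~\ref{sec:eigen}, $\beta\ge4$ is an even integer and $h>0$.

\subsection{Construction}
The space $V=\bigoplus_{\gamma\in\ZZ^r}\pi_\gamma$ is the vertex algebra of the lattice $\sqrt\beta\,\ZZ^r$, and $e^\gamma$ has weight $\beta|\gamma|^2/2$. No cocycle is needed, because all scalar products are even. The algebra $V$ acts on $\Fcal=\bigoplus_{a\in\ZZ^r}\Fcal_a$ by fields on the cylinder, and $e^\gamma(x)$ maps $\Fcal_a$ to a completion of $\Fcal_{a+\beta\gamma}$.

We use the following standard facts \cite{Z96}. The matrix elements of $A_1(x_1)\cdots A_k(x_k)$ converge for $\operatorname{Re}x_1>\dots>\operatorname{Re}x_k$ to rational functions of the $e^{x_i}$. These functions do not depend on the order of the factors, and their only poles on the cylinder are on the diagonals. A product of fields always means this continuation. With $\sh x=2\sinh(x/2)$ and $\varphi'=J$,
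\begin{equation}\label{eq:wick}
e^{\gamma_1}(x_1)\cdots e^{\gamma_k}(x_k)=\prod_{i<i'}\sh(x_i-x_{i'})^{\beta\gamma_i\cdot\gamma_{i'}}\ \no{\exp\sum_i\gamma_i\cdot\varphi(x_i)} .
\end{equation}
The normally ordered factor has entire matrix elements. If $\sum_i\gamma_i=0$, its ground-state expectation is $\exp\sum_i(\gamma_i\cdot a)x_i$.

We also use that
\begin{equation}\label{eq:faithful}
o(A)=0\text{ on }\Fcal\quad\Longleftrightarrow\quad A\in\partial V .
\end{equation}
Indeed, for a simple vertex operator algebra of CFT type, the kernel of $o$ is the sum of $\partial V$ and of the weight one elements in this kernel \cite{DLMM98}. Here $V\subset\Fcal$, and the weight one space is spanned by the $J_l$, whose zero modes are linearly independent on $V$.

\begin{defn}
Put $V_l(x)=e^{\epsilon_l}(x+h/2)\,e^{-\epsilon_{l+1}}(x-h/2)$ and $U(x)=h^{\beta-1}\sum_lV_l(x)$. The \emph{deformed integrals of motion} are
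\[
\Q_k=\oint\!\cdots\!\oint U(x_1)\cdots U(x_k),\qquad\operatorname{Re}x_1=\dots=\operatorname{Re}x_k=0 .
\]
We write $\Q(\lambda)=\sum_{k\ge0}\lambda^k\Q_k/k!$ and $\log\Q(\lambda)=\sum_{k\ge1}\lambda^k\R_k$.
\end{defn}

By \eqref{eq:wick}, a pair $V_l(y),V_l(x)$ contributes the factor $\sh(y-x)^{2\beta}$ to the integrand. A pair $V_l(y),V_{l+1}(x)$ contributes $\sh(y-x-h)^{-\beta}$, where for $r=2$ this rule applies in both orders. Thus the only poles are at $x_i-x_{i'}=\pm h$, and the contours may be moved slightly and independently. All the operators above commute with translations of $x$, so a matrix element of a product of them is a finite sum.

\subsection{Locality}
A \emph{cluster of weight $d$} is a finite linear combination of products
\[
X(x)=A_1(x+m_1h)\cdots A_k(x+m_kh).
\]
Here the $m_i\in\frac12+\ZZ$ are distinct, the $A_i\in\pi_{\gamma_i}$ are homogeneous of total weight $d$, and $\sum_i\gamma_i$ lies in the root lattice $\sum_l\ZZ\alpha_l$. The integral $o(X)=\oint X(x)$ does not depend on the circle. Let $\Lfr$ be the complex span of the operator-valued functions $h^{d-1}o(X)$, where $X$ is a cluster of weight $d$. For example, $\Q_1\in\Lfr$.

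\begin{lem}\label{lem:cluster}
\mbox{}
\begin{enumerate}
\item Let $X,X'$ be clusters of weights $d,d'$. The product $X(y)X'(x)$ has finitely many poles $y=x+mh$ with $m\in\ZZ$. At each of them, the residue in either variable is a cluster of weight $d+d'-1$ in the other variable.
\item The space $\Lfr$ is a Lie algebra.
\item Every $M\in\Lfr$ has a Laurent expansion $M=\sum_{w\ge0}h^{w-1}o(M_w)$, where $M_w\in V$ has weight $w$. Moreover $M_w\in\pi$ for $w<\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $y=x+mh+u$ and expand at $u=0$. Each colliding pair of factors $A,A'$ is replaced by $Y(A,u)A'$, and each remaining factor $A$ of $X$ by $e^{u\partial}A$. The coefficient of $u^{-1}$ is a finite sum of products of total weight $d+d'-1$. This computation remains valid in the presence of further fields at generic points. The other residue is treated by exchanging $X$ and $X'$.

(2) The commutator $[o(X),o(X')]$ is the integral of the sum of the residues in (1).

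(3) The expansion of $A_1(x+u_1)\cdots A_k(x+u_k)$ at $u=0$ is the field of $Y(A_1,u_1)\cdots Y(A_k,u_k)\mathbf 1$. The weight $w$ component of this state is a rational function of $u$, homogeneous of degree $w-d$, with poles only at $u_i=u_{i'}$. Now substitute $u_i=m_ih$. The last assertion holds because $|\gamma|^2\ge2$ for nonzero $\gamma$ in the root lattice.
\end{proof}

\begin{thm}\label{thm:local}
Every $\R_k$ belongs to $\Lfr$.
\end{thm}

\begin{proof}
Place $x_i$ on the circle $\operatorname{Re}x_i=\rho_i$, where $h/2>\rho_1>\dots>\rho_k>0$. Move the first circle to the right and keep the others fixed. The integral can change only when $\operatorname{Re}x_1$ crosses one of the values $\rho_i+mh$ with $i\ge2$ and $m\ge1$. These values are distinct, so they are met one at a time.

A crossing can equally be produced by a small displacement of the circle of $x_i$. Hence the correction term is, up to sign, the integral of the residue with respect to $x_i$ at $x_i=x_1-mh$. By Lemma~\ref{lem:cluster}(1), in this term the factor $U(x_i)$ has been absorbed into a new cluster in the variable $x_1$. Each absorption raises both the weight of the cluster and the power of $h$ in front of it by $\beta-1$. In every term, we continue to move the circle of $x_1$ to the right from its current position.

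After finitely many crossings, the cluster in each term lies to the right of all other fields. Such a term is then the operator product of an element of $\Lfr$ with the integral over the variables that were not absorbed. Collect the terms in which a given set $B\subset\{2,\dots,k\}$ has been absorbed. The admissible sequences of residues depend only on the relative order of the $\rho_i$ with $i\in B$. So the sum of these terms is $Z_{|B|}\Q_{k-1-|B|}$, where $Z_b\in\Lfr$ depends only on $b$. We obtain
\[
\Q_k=\sum_{b=0}^{k-1}\binom{k-1}{b}Z_b\,\Q_{k-1-b},\qquad\text{that is,}\qquad\frac{d\Q}{d\lambda}=\Big(\sum_{b\ge0}\frac{\lambda^b}{b!}Z_b\Big)\Q(\lambda).
\]
By the Magnus expansion \cite{M54}, each coefficient of $\log\Q(\lambda)$ is a linear combination of iterated commutators of the $Z_b$. It therefore lies in $\Lfr$ by Lemma~\ref{lem:cluster}(2).
\end{proof}

\subsection{Leading terms}
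The next proposition is proved in Appendix~\ref{app}. The operator $\Hs$ in it is the first Hamiltonian of the quantum intermediate long wave hierarchy \cite{L13,FJM17}, written in a cyclically symmetric form.

\begin{prop}\label{prop:commute}
\mbox{}
\begin{enumerate}
\item Every $\Q_k$ commutes with $\Q_1$.
\item Every $\Q_k$ commutes with an operator $\Hs$ which preserves each graded piece of each $\Fcal_a$. Up to a scalar on $\Fcal_a$,
\[
\Hs=-\frac{\beta-1}{rh}\,o(\bar J^2)+o(C+D)+O(h),\qquad C=\frac13\sum_lJ_l^3,
\]
where $D\in\pi'$ has weight $3$.
\end{enumerate}
\end{prop}

The screening operators impose no condition on the factor $\pi''$. The following lemma controls this factor.

\begin{lem}\label{lem:hopf}
Let $F\in\pi''\setminus\partial\pi''$ have weight $w$, and suppose that $F_{(0)}\bar J^3\in\partial\pi''$. Then $\vev F$ is a polynomial of degree exactly $w$ in $\sum_la_l$.
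\end{lem}

\begin{proof}
The case $w=0$ is clear, so let $w>0$. Write $b_k=\partial^k\bar J$. We may assume that the part $F^{\mathrm{top}}$ of highest polynomial degree is not a total derivative, so that $G=\delta F^{\mathrm{top}}/\delta b_0\ne0$. The part of highest possible polynomial degree in $F_{(0)}\bar J^3$ comes from a single contraction and equals $3r\beta\,b_0^2\,\partial G$. Hence $Gb_0b_1$ is a total derivative. We take its variational derivative and use that the linearization of $G$ is self-adjoint. This gives $\xi G=0$, where
\[
\xi=\sum_{k\ge1}\big(\partial^k(b_0b_1)-b_0b_{k+1}\big)\frac{\partial}{\partial b_k}=b_1\Big(b_1\frac{\partial}{\partial b_1}+\sum_{k\ge2}(k+1)b_k\frac{\partial}{\partial b_k}\Big)+\xi_0 ,
\]
and $\xi_0$ preserves the degree in $b_1$. The operator in parentheses multiplies every monomial outside $\CC[b_0]$ by a positive number. Among the monomials of $G$ outside $\CC[b_0]$, those of highest degree in $b_1$ would therefore give a nonzero contribution to $\xi G$. So $G\in\CC[b_0]$, and $F^{\mathrm{top}}$ is a nonzero multiple of $\bar J^w$.
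\end{proof}

\begin{prop}\label{prop:leading}
Suppose that $\beta>w+1$ and that the assertions of Theorem~\ref{thm:FF} hold in all weights at most $w$. Let $M$ be a complex linear combination of the $\R_k$ whose expansion begins with $h^{w-1}o(M_w)$. Then
\[
M_w\equiv I+F\pmod{\partial\pi},\qquad I\in\Ical_{w-1},\quad F\in\pi'',
\]
where either $F=0$ or $\vev F$ has degree exactly $w$ in $\sum_la_l$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:local} and Lemma~\ref{lem:cluster}(3), both $M_w$ and $M_{w+1}$ lie in $\pi$. The expansion of $\Q_1$ begins with $h^{\beta-1}\sum_lo(e^{\alpha_l})$. The leading term of $[\Q_1,M]=0$ together with \eqref{eq:faithful} gives $S_lM_w\in\partial\pi_{\alpha_l}$ for all $l$.

The positive weight part of $\pi''$ is a graded torsion-free $\CC[\partial]$-module. It is therefore free, say $\CC[\partial]\otimes E$. For every $\CC[\partial]$-module $N$ we get a natural isomorphism
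\[
(N\otimes\pi'')/\partial(N\otimes\pi'')\simeq N/\partial N\ \oplus\ (N\otimes E).
\]
We apply it to the source and the target of each $S_l$. The first component of $M_w$ is then an element $I\in\Ical_{w-1}$, or a constant if $w=0$. The second component lies in $\big(\bigcap_l\ker S_l|_{\pi'}\big)\otimes E$, hence in $\mathbf 1\otimes E$ by Theorem~\ref{thm:FF}(2). This proves that $M_w\equiv I+F$ with $F\in\pi''$. We take $F=0$ if it is a total derivative.

Next, the coefficient of $h^{w-1}$ in $[\Hs,M]=0$ gives, again by \eqref{eq:faithful},
\[
\frac{\beta-1}{r}\,(\bar J^2)_{(0)}M_{w+1}+(I+F)_{(0)}(C+D)\in\partial\pi .
\]
Let $\pr:\pi\to\pi''$ be the projection which kills the positive weight part of $\pi'$. It commutes with $\partial$ and with $F_{(0)}$. The operator $(\bar J^2)_{(0)}$ is a multiple of $1\otimes\partial$, so $\pr$ sends the first term into $\partial\pi''$. If $I\ne0$, then $w\ge2$ and $I_{(0)}$ raises the weight in $\pi'$, so $\pr\circ I_{(0)}=0$. Since $\pr(C+D)=\bar J^3/3r^2$, we conclude that $F_{(0)}\bar J^3\in\partial\pi''$. Now apply Lemma~\ref{lem:hopf}.
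\end{proof}

\section{Ground-state expectations of the deformed integrals}\label{sec:eigen}
In this section, we compute $\vev{\Q(\lambda)}$ exactly and deduce the expansion of $\vev{\R_{rj}}$. We fix $a\in\ZZ^r$ and put
\[
t=\frac{rh}{\beta-1},\qquad\zeta=\Big(\frac{\lambda h^{\beta-1}}{(\beta-1)!}\Big)^r,\qquad p(s)=\begin{cases}e^{-ts}P(s)&\text{if }s>-\min_la_l,\\0&\text{otherwise,}\end{cases}\qquad s\in\ZZ .
\]

\subsection{Evaluation by Jack polynomials}
Let $\Pcal_\kappa$ be the Jack polynomials in $j$ variables with parameter $1/\beta$. We extend them to all weakly decreasing $\kappa\in\ZZ^j$ by the rule $\Pcal_{\kappa+(1^j)}=z_1\cdots z_j\Pcal_\kappa$. Put $\Delta(z)=\prod_{i\ne i'}(1-z_i/z_{i'})^\beta$. By \cite[Chapter VI, Section 10]{M95}, there are constants $b_\kappa$ and $n_\kappa$ such that
\begin{gather}
\prod_{i,i'}(1-w_{i'}/z_i)^{-\beta}=\sum_{\kappa_j\ge0}b_\kappa\Pcal_\kappa(z^{-1})\Pcal_\kappa(w),\qquad\frac1{j!}\oint\Delta(z)\Pcal_\kappa(z^{-1})\Pcal_\mu(z)=\delta_{\kappa\mu}n_\kappa,\label{eq:jack}\\
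b_\kappa n_\kappa=\prod_{i=1}^j\binom{\kappa_i+\beta(j-i)+\beta-1}{\beta-1}\qquad\text{for }\kappa_j\ge0.\label{eq:norm}
\end{gather}

\begin{lem}\label{lem:rods}
We have
\[
\vev{\Q(\lambda)}=\sum_{j\ge0}\zeta^j\sum_{\substack{s\in\ZZ^j\\ s_i-s_{i+1}\ge\beta}}\ \prod_{i=1}^j\ \prod_{|m|<\beta/2}p(s_i+m).
\]
\end{lem}

\begin{proof}
Only products of total charge zero contribute. They contain the same number $j$ of currents $V_l$ for each $l$. Let $z^{(l)}$ be the $j$-tuple of the exponentials of the arguments of these currents. By \eqref{eq:wick}, the coefficient of $(\lambda h^{\beta-1})^{rj}$ in $\vev{\Q(\lambda)}$ is
\[
\frac1{(j!)^r}\oint\prod_l\Delta(z^{(l)})\,K_l\big(z^{(l)},e^{-h}z^{(l-1)}\big),\qquad K_l(z,w)=\prod_i\Big(\frac{z_i}{w_i}\Big)^{a_l-j\beta/2}\prod_{i,i'}\Big(1-\frac{w_{i'}}{z_i}\Big)^{-\beta}.
\]
By \eqref{eq:jack}, $K_l(z,w)=\sum_\mu b_{\kappa^l}\Pcal_\mu(z^{-1})\Pcal_\mu(w)$, where $\kappa^l_i=\mu_i+a_l-j\beta/2$ and the sum is restricted by $\kappa^l_j\ge0$. Since $n_\mu=n_{\kappa^l}$, orthogonality turns the integral into
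\[
\sum_\mu e^{-rh|\mu|}\prod_lb_{\kappa^l}n_{\kappa^l}.
\]
Put $s_i=\mu_i+\beta(j+1-2i)/2$. Then $|\mu|=\sum_is_i$, and the conditions on $\mu$ become $s_i-s_{i+1}\ge\beta$ and $s_j\ge\beta/2-\min_la_l$. The $i$-th factor of \eqref{eq:norm} for $\kappa^l$ equals $\prod_{|m|<\beta/2}(s_i+m+a_l)/(\beta-1)!$. Finally, $e^{-rhs_i}=\prod_{|m|<\beta/2}e^{-t(s_i+m)}$, and the truncation of $p$ imposes the lower bound on $s_j$.
\end{proof}

The right-hand side is the partition function of hard rods of length $\beta$ on $\ZZ$. We compute its logarithm from the cycle expansion of a determinant. Put $z=e^x$, and let $p(\partial)$ act by $z^s\mapsto p(s)z^s$. We expand $W^{-1}=z^{-1}(1-z^{\beta-1})^{-1}$ at $z=0$.

\begin{lem}\label{lem:trace}
Let $\nu=j(\beta-1)$ with $j\ge1$. The coefficient of $\zeta^j$ in $\log\vev{\Q(\lambda)}$ is
\[
\frac{(-1)^{j-1}}{\nu}\tr\big(p(\partial)W^{-1}\big)^\nu ,
\]
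where the trace is the sum of the diagonal entries in the basis $z^s$, $s\in\ZZ$.
\end{lem}

\begin{proof}
Both sides are absolutely convergent sums of products of values of $p$. So it suffices to treat a function $p$ of finite support, whose values we regard as formal variables. Restrict the matrix $T=p(\partial)z^{-1}-\zeta z^{\beta-1}$ to a large finite interval of exponents.

In the graph of $T$, one moves down by $1$ or up by $\beta-1$. Follow a cycle without repeated vertices from its lowest vertex. The first step goes up. There is no second upward step, since the cycle would later descend through the starting vertex of that step. So each cycle occupies $\beta$ consecutive vertices, and its weight is $-\zeta$ times the product of the values of $p$ at the lowest $\beta-1$ of them. By Lemma~\ref{lem:rods}, $\vev{\Q(\lambda)}=\det(1-T)$. Since $\det(1+\zeta z^{\beta-1})=1$, we get
\[
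\log\vev{\Q(\lambda)}=-\sum_{\nu\ge1}\frac1\nu\tr\Big(p(\partial)z^{-1}(1+\zeta z^{\beta-1})^{-1}\Big)^\nu .
\]
A diagonal entry of the $\nu$-th term contains $\zeta^j$ only if $\nu=j(\beta-1)$.
\end{proof}

\subsection{Expansion at $h=0$}
For $w\ge0$, define a rational function of $\nu$ with coefficients in $\CC[a]$ by
\begin{equation}\label{eq:phi}
\phi_w(\nu)=\sum_{e+m=w}\frac{\nu^m\,\mathsf m_\nu\big(c_{e,m}(\nu)\big)}{r\nu(r\nu-1)\cdots(r\nu-m+1)} .
\end{equation}

\begin{prop}\label{prop:expansion}
Let $j\ge1$ and $\nu=j(\beta-1)$. There is a nonzero constant $C_j$, independent of $a$ and $h$, such that
\[
\vev{\R_{rj}}=C_j\sum_{w=0}^{r\nu}t^{w-1}\phi_w(\nu)+O(h^{\beta-rj}).
\]
\end{prop}

\begin{proof}
The truncation in the definition of $p$ makes the diagonal entries in Lemma~\ref{lem:trace} vanish for $s\ll0$, and does not affect them for $s\gg0$. Each entry is regular at $t=0$. Modulo functions regular at $t=0$, the trace is therefore the sum over $s\ge0$ of the constant terms in $z$ of $z^{-s}(e^{-t\partial}\Lcal)^\nu z^s$.

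The constant term kills derivatives. So, as in \eqref{eq:period}, the constant term of $W^{-\nu}f(v)$ is $A_\nu\mathsf m_\nu(f)$, where $A_\nu=\binom{\nu+j-1}{j}\ne0$. We insert \eqref{eq:symbol}, in which only $m\le r\nu$ occurs, and use that $\sum_{s\ge0}s^ke^{-\nu ts}-k!\,(\nu t)^{-k-1}$ is regular at $t=0$. The result is
\[
\tr\big(p(\partial)W^{-1}\big)^\nu=A_\nu\,(r\nu)!\,(\nu t)^{-r\nu-1}\sum_{w=0}^{r\nu}t^w\phi_w(\nu)+O(1).
\]
Since $\zeta^j$ is a nonzero constant times $\lambda^{rj}t^{r\nu}$, the coefficient of $\lambda^{rj}$ in $\log\vev{\Q(\lambda)}$ has the asserted expansion, with error $O(h^{r\nu})$. Note that $r\nu\ge\beta$.

It remains to compare $\log\vev{\Q}$ with $\vev{\log\Q}$. Write $\R_k=\R_k^0+\R_k^1$, where $\R_k^0$ is the part which preserves each $\Fcal_a$. The vector $|a\rangle$ is an eigenvector of $\R_k^0$, with eigenvalue $\vev{\R_k}$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:cluster}(3), we have $\R_k^0=O(h^{-1})$ and $\R^1_k=O(h^{\beta-1})$. After the substitution $\lambda=h\mu$, the coefficients of all powers of $\mu$ are regular at $h=0$, and $\Q\equiv\exp\sum_k\lambda^k\R_k^0$ modulo $h^\beta$. Hence the coefficient of $\lambda^k$ in $\log\vev{\Q(\lambda)}$ is $\vev{\R_k}+O(h^{\beta-k})$.
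\end{proof}

\section{Connection between local integrals of motion and WKB periods}\label{sec:main}
In this section, we combine the operators $\R_{rj}$ and prove the main theorem. Fix $n\ge1$ with $r\nmid n$, put $N=4n+5$, and let $\beta>rN+n+2$ be even. Write $\nu_j=j(\beta-1)$.

\begin{lem}\label{lem:interpolation}
There are complex numbers $d_1,\dots,d_N$, independent of $a$, such that
\[
\sum_{j=1}^Nd_j\,\phi_w(\nu_j)=\begin{cases}0&\text{if }0\le w\le n,\\ \Phi_n&\text{if }w=n+1.\end{cases}
\]
\end{lem}

\begin{proof}
By \eqref{eq:moments}, $\mathsf m_\nu(v^k)$ is a rational function of $\nu$ which is bounded at infinity, and its denominator divides $(\nu+1)\cdots(\nu+k)$. Put
\[
B(\nu)=\prod_{k=1}^{n+1}(\nu+k)\prod_{k=0}^n(r\nu-k).
\]
Lemma~\ref{lem:symbol}(1) shows that $B\phi_w$ is a polynomial in $\nu$ of degree less than $N$ for $w\le n+1$. The function $B$ has a simple zero at $n/r$ and does not vanish at the $\nu_j$. By Lagrange interpolation, there are $d_j$ such that
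\[
\sum_jd_j\phi(\nu_j)=r\cdot n!\,(r/n)^{n+1}\Res_{\nu=n/r}\phi
\]
whenever $B\phi$ is a polynomial of degree less than $N$.

A term of \eqref{eq:phi} can have a pole at $\nu=n/r$ only if $m\ge n+1$. So the residue vanishes for $w\le n$. For $w=n+1$, only the term $(e,m)=(0,n+1)$ contributes. By Lemma~\ref{lem:symbol}(2), its residue is $(n/r)^{n+1}\Phi_n/(r\cdot n!)$.
\end{proof}

\begin{defn}
With $t=rh/(\beta-1)$, we set
\[
\Rfr_n=\frac1{t^{n}}\sum_{j=1}^N\frac{d_j}{C_j}\,\R_{rj}.
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $r\ge2$, and let $n\ge1$ be not divisible by $r$. There is a nonzero polynomial $c_n(\beta)$ such that
\begin{equation}\label{eq:main}
o(I_n)\,|a\rangle=c_n(\beta)\,\Phi_n(a)\,|a\rangle\qquad\text{for all }a\in\CC^r\text{ and all }\beta .
\end{equation}
Moreover, for all sufficiently large even $\beta$, the matrix elements of $c_n(\beta)\Rfr_n$ on $\Fcal$ converge to those of $o(I_n)$ as $h\to0$.
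\end{thm}

\begin{proof}
We argue by induction on $n$. Let $\beta>rN+n+2$ be an even integer so large that the following hold:
\begin{itemize}
\item the assertions of Theorem~\ref{thm:FF} are valid in all weights at most $n+1$;
\item $I_k$ spans $\Ical_k$ for all $k\le n$ with $r\nmid k$;
\item $c_k(\beta)\ne0$ for all $k<n$ with $r\nmid k$.
\end{itemize}
By Proposition~\ref{prop:expansion} and Lemma~\ref{lem:interpolation},
\begin{equation}\label{eq:vevR}
\vev{\Rfr_n}=\Phi_n(a)+O(h)\qquad\text{for all }a\in\ZZ^r .
\end{equation}
The operator $M=h^n\Rfr_n$ is a complex linear combination of the $\R_k$. Let $h^{w-1}o(M_w)$ be the first nonzero term of its expansion. Since $\Phi_n\ne0$, we have $w\le n+1$. Write $M_w\equiv I+F$ as in Proposition~\ref{prop:leading}. The polynomial $\vev I$ depends only on the differences $a_l-a_m$, whereas $\vev F$ depends only on $\sum_la_l$.

Suppose that $w\le n$. Then \eqref{eq:vevR} gives $\vev I+\vev F=0$ on $\ZZ^r$, hence identically. So $\vev I$ is constant. By the induction hypothesis and Lemma~\ref{lem:symbol}(3), every nonzero element of $\Ical_{w-1}$ has a nonconstant ground-state eigenvalue. Thus $I=0$. Then $\vev F=0$, so $F=0$ by Proposition~\ref{prop:leading}. This contradicts the choice of $w$.

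Therefore $w=n+1$, and $\vev I+\vev F=\Phi_n$. By Lemma~\ref{lem:symbol}(3), $\vev F$ is constant. Since $w>0$, Proposition~\ref{prop:leading} gives $F=0$. We have shown that
\[
\lim_{h\to0}\Rfr_n=o(I),\qquad I\in\Ical_n,\qquad\vev I=\Phi_n .
\]
In particular, $\vev{I_n}$ is a nonzero multiple of $\Phi_n$ for infinitely many values of $\beta$.

By Lemma~\ref{lem:symbol}(3), some monomial in $a$ has a nonzero coefficient in $\Phi_n$ which is independent of $\beta$. Let $c_n(\beta)$ be the coefficient of this monomial in $\vev{I_n}$ divided by its coefficient in $\Phi_n$. Then $c_n$ is a nonzero polynomial. The difference $\vev{I_n}-c_n(\beta)\Phi_n$ lies in $\CC[a,\beta]$ and vanishes for infinitely many $\beta$, so it is zero. This proves \eqref{eq:main}. For the even values of $\beta$ considered above, it also gives $I_n=c_n(\beta)I$ in $\Ical_n$, which is the last assertion.
\end{proof}

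\begin{ex}
Let $r=2$ and $(a_1,a_2)=(a,-a)$. After the change of variable $y=\mathrm{const}\cdot e^{\beta x/2}$ and a gauge transformation, \eqref{eq:ODE} becomes the Schr\"odinger equation with potential $y^{2\alpha}+\ell(\ell+1)/y^2$, where $\alpha=1/\beta-1$ and $\ell+\frac12=2a/\beta$. The first two periods are
\[
\Phi_1=-\frac12\Big(a^2-\frac\beta{24}\Big),\qquad\Phi_3=\frac38\Big(a^4-\frac{\beta a^2}4-\frac{\beta(4\beta^2-17\beta+4)}{960}\Big).
\]
The Virasoro central charge and highest weight are $c=13-6(\beta+\beta^{-1})$ and $\Delta=a^2/\beta+(c-1)/24$. In these variables,
\[
-\frac{2}{\beta}\,\Phi_1=\Delta-\frac c{24},\qquad\frac{8}{3\beta^2}\,\Phi_3=\Delta^2-\frac{c+2}{12}\Delta+\frac{c(5c+22)}{2880}.
\]
These are the eigenvalues of the first two quantum KdV Hamiltonians listed in \cite{BLZ96}, as Theorem~\ref{thm:main} requires.
\end{ex}

\appendix
\section{Commutation relations of the deformed integrals}\label{app}
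This appendix contains the proof of Proposition~\ref{prop:commute}. The first part is a cancellation of poles of the kind familiar from the shuffle algebras of Feigin and Odesskii. The second follows the collective field computation of \cite{AMOS95}.

\subsection{Commutation with $\Q_1$}
The function $\Psi=U(y)U(x_1)\cdots U(x_k)$ is symmetric in its $k+1$ arguments. Give the $x_i$ distinct small real parts $\rho_i$. Moving the circle of $y$ from the far right to the far left gives
\[
[\Q_1,\Q_k]=\sum_{i=1}^k\oint\big(\Res_{y=x_i+h}\Psi+\Res_{y=x_i-h}\Psi\big).
\]
Fix $i$, write $x=x_i$, and put $G(x)=\Res_{y=x+h}\Psi$. By the symmetry in $y$ and $x$, the second residue is taken along the same divisor as the first, but with respect to the other variable. So it equals $-G(x-h)$ plus a total derivative in $x$. It suffices to show that $G$ has no pole in the strip $\rho_i-h\le\operatorname{Re}x\le\rho_i$. The only candidates are $x=x'$ and $x=x'-h$, where $x'$ is one of the remaining variables.

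A term of $\Psi$ contributes to $G$ only if it contains $V_l(y)V_{l+1}(x)$ for some $l$. Near $x=x'$ and $y=x+h$, such a term has a second singular factor only if it contains $V_{l+1}(x')$. It is then a holomorphic function times
\[
(y-x-h)^{-\beta}(y-x'-h)^{-\beta}(x-x')^{2\beta}.
\]
Near $x=x'-h$ and $y=x+h$, there is a second singular factor only if the term contains $V_l(x')$. It is then a holomorphic function times
\[
(y-x-h)^{-\beta}(x'-x-h)^{-\beta}(y-x')^{2\beta}.
\]
Both displayed expressions are homogeneous of degree $0$ in the local coordinates. Hence the residue in $y$ vanishes at the point in question, and $G$ is regular there. This proves Proposition~\ref{prop:commute}(1).

\subsection{Commutation with $\Hs$}
Let $(\mathsf E\varphi)_l(x)=\varphi_{l+1}(x-h)$. The operator $1-\mathsf E$ is invertible on nonzero Fourier modes, and $\mathsf E^*=\mathsf E^{-1}$. So $K=(1+\mathsf E)(1-\mathsf E)^{-1}\partial$ is self-adjoint on these modes. We let $K$ act by $0$ on constants and define
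\[
\Hs=o(C)+\Hs_2,\qquad\Hs_2=-\frac{\beta-1}2\oint\no{J\cdot KJ} .
\]
Consider a nonzero Fourier mode. On the line spanned by $(1,\dots,1)$ we have $K=2/h+O(h)$. On its orthogonal complement, $K$ is a constant matrix times $\partial$, plus $O(h)$. This gives the expansion of $\Hs$ stated in Proposition~\ref{prop:commute}(2).

Let $\Psi=V_{l_1}(x_1)\cdots V_{l_k}(x_k)$. We regard it as a function of the $2k$ points $x_i^\pm=x_i\pm h/2$, and put
\[
\Theta=\sum_i\no{\big(J'_{l_i}(x_i^+)+J'_{l_i+1}(x_i^-)\big)\Psi} ,
\]
where the scalar factor of \eqref{eq:wick} is kept. We have $[\Hs_2,\varphi]=-\beta(\beta-1)KJ$. This commutator preserves both the creation and the annihilation operators, so it acts as a derivation inside normally ordered products. The exponent of $V_l(x)$ is $((1-\mathsf E)\varphi)_l(x+h/2)$, and $(1-\mathsf E)KJ=(1+\mathsf E)J'$. Hence
\begin{equation}\label{eq:H2}
[\Hs_2,\Psi]=-\beta(\beta-1)\Theta .
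\end{equation}

For $\eta=\pm1$, Wick's formula gives
\[
C_{(0)}e^{\eta\epsilon_l}=(\eta\beta J_l^2+\beta^2\partial J_l)e^{\eta\epsilon_l}=\eta\beta\,\partial^2e^{\eta\epsilon_l}+\beta(\beta-1)(\partial J_l)e^{\eta\epsilon_l}.
\]
The field of $(\partial J_l)e^{\eta\epsilon_l}$ is $\no{J'_l(x)e^{\eta\epsilon_l}(x)}+\frac{\eta\beta}{12}e^{\eta\epsilon_l}(x)$. The last terms cancel in $[o(C),\Psi]$, because each sign occurs $k$ times. The contraction of $J_l'(x)$ with $e^{\eta'\epsilon_l}(x')$ is $-\eta'\beta/\sh(x-x')^2$. Thus normal ordering of the whole product adds a term proportional to $(\eta+\eta')/\sh(x-x')^2$ for each pair of points with the same index $l$.

These terms vanish for pairs with opposite signs. The pairs with equal signs are $(x_i^+,x_{i'}^+)$ and $(x_i^-,x_{i'}^-)$ with $l_i=l_{i'}$, and their contributions cancel each other. Therefore
\[
[o(C),\Psi]=\beta\sum_i\big(\partial_{x_i^+}^2-\partial_{x_i^-}^2\big)\Psi+\beta(\beta-1)\Theta .
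\]
Adding \eqref{eq:H2}, we find $[\Hs,\Psi]=\beta\sum_i\partial_{x_i}\big(\partial_{x_i^+}-\partial_{x_i^-}\big)\Psi$. This is a sum of total derivatives of functions which are regular on the contours. So $[\Hs,\Q_k]=0$, which proves Proposition~\ref{prop:commute}(2).

\end{document}
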